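\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newcommand{\ii}{{\rm i}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\RZ}{{\bf R}}
\newcommand{\ZZ}{{\bf Z}}
\newcommand{\dr}{{\rm dr}}
\newenvironment{pf}{\noindent{\it Proof.}\ }{\hfill$\Box$\par\medskip}

\begin{document}

\begin{center}
{\LARGE\bf Bethe Ansatz Equations of the Six-Vertex Model\\[2mm]
in External Fields and the Distribution of Their Roots}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{5mm}

\begin{abstract}
We study the solution of the Bethe Ansatz equations which gives the largest eigenvalue of the six-vertex transfer matrix in a horizontal field. Its roots are not real. We prove that they fill an analytic arc as the size tends to infinity, and we find their limiting distribution. This establishes the formula of Sutherland, Yang and Yang (1967) for the free energy, for all positive weights and all horizontal and vertical fields. We deduce that the surface tension is real analytic and strictly convex away from the central slope and the ferroelectric coexistence region, and we prove the relation of Noh and Kim for its Hessian.
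\end{abstract}

\section{Introduction}

The spin $\frac12$ XXZ chain and the six-vertex model are solved by the same system of algebraic equations. In the six-vertex model every edge of the square lattice is empty or occupied. At each vertex the number of occupied edges to the left and below equals the number to the right and above. A vertex has weight $a>0$ if none or all of its edges are occupied, $b>0$ if just two collinear edges are, and $c>0$ if the occupied edges form a corner. A horizontal field $h\in\RZ$ gives a factor $e^{h/2}$ to each occupied horizontal edge and $e^{-h/2}$ to each empty one.

Let $T_{L,N}(h)$ be the transfer matrix for periodic rows of $L$ vertices with $N$ occupied vertical edges, and let $\Lambda_{L,N}(h)$ be its Perron--Frobenius eigenvalue. The matrix commutes with the XXZ Hamiltonian with hopping amplitudes $e^{\pm h}$ and anisotropy $\Delta=(a^2+b^2-c^2)/2ab$. The thermodynamics of the model is contained in
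\begin{equation}\label{Fdef}
F(n,h)=\lim_{L\to\infty,\ N/L\to n}L^{-1}\log\Lambda_{L,N}(h).
\end{equation}
Indeed, a vertical field $h'$ only multiplies $T_{L,N}$ by $e^{h'(N-L/2)}$, so the logarithm of the partition function per site in both fields is $\max_n\,[F(n,h)+h'(n-\frac12)]$. The eigenvalues of $T_{L,N}(h)$ are expressed through the Bethe Ansatz equations
\begin{equation}\label{BAE}
z_j^L=(-1)^{N-1}e^{hL}\prod_{l\ne j}\frac{1-2\Delta z_j+z_jz_l}{1-2\Delta z_l+z_jz_l},\qquad 1\le j\le N .
\end{equation}

Ismail, Lin and Roan \cite{ILR}, working mainly with the open chain, placed such equations in the setting of Heine and Stieltjes: the unknowns are the zeros of a polynomial solution of a second order $q$-difference equation. They singled out the behavior of these zeros for large size, and their limiting distribution, as the problem that matters for statistical mechanics. Here we solve that problem for the solution of (\ref{BAE}) which determines (\ref{Fdef}).

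For $h=0$ and $\Delta<1$ the roots are real in a suitable variable. This case goes back to Yang and Yang \cite{YY} and Lieb \cite{Li}. The convergence of the root distribution was proved for part of the range of $\Delta$ by Dorlas and Samsonov \cite{DS}, and in general by Kozlowski \cite{Ko} and by Duminil-Copin, Kozlowski, Krachun, Manolescu and Tikhonovskaia \cite{DKKMT}.

For $h\neq0$ the roots leave the real line. Sutherland, Yang and Yang \cite{SYY} announced a formula for $F(n,h)$ under the hypothesis that they fill a smooth arc. It was developed by Lieb and Wu \cite{LW}, Nolden \cite{No}, Bukman and Shore \cite{BS}, and Noh and Kim \cite{NK}, and it is an input to the theory of limit shapes \cite{RS}. To our knowledge it has remained unproved when both fields are present. The exceptions are cases with additional structure: free fermions, the stochastic case $\cosh h=\Delta$ with its coexistence region \cite{GS}, \cite{Ag}, and the five-vertex degeneration \cite{GKW}.

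We prove the hypothesis and the formula for all $a,b,c>0$.
\begin{itemize}
\item The roots converge uniformly to the quantiles of a positive measure on an analytic arc (Theorem \ref{roots}).
\item The limit (\ref{Fdef}) exists for all $n$ and $h$, and is given by a linear integral equation on a real interval (Theorem \ref{free}).
\item The surface tension is real analytic with positive definite Hessian, except at the central slope and in the ferroelectric coexistence region. The determinant of the Hessian is $\pi^2/\xi^4$, where $\xi$ is the dressed charge, as predicted in \cite{NK} (Theorem \ref{tension}). Strict convexity was known for $c\ge\max(a,b)$ by probabilistic methods \cite{LT}.
\end{itemize}

The arc is a level curve of a harmonic function, as for Jacobi polynomials with nonclassical parameters \cite{KM}. We study this function on the chord of the arc, a device already used in \cite{No}, \cite{BS}. For $\Delta\le0$ we control it with the resolvent of \cite{YY}, which was used in a similar way for the dressed energy in \cite{FGK}. The main difficulty is $\Delta>0$. The arc can then be much deeper than the strip in which the scattering kernel is regular, and one must show that it never meets its own $q$-translate. This follows from Lemma \ref{key}. The passage to finite $L$ combines the implicit function theorem with continuation in a parameter, as in \cite{DKKMT}. Our continuation starts from $h=\infty$.

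Section 2 fixes the parametrization, and Section 3 treats the integral equation. The arc is constructed in Section 4 and the Bethe roots in Section 5. Sections 6 and 7 deal with the free energy and the surface tension.

\medskip
{\bf Convention.} We write $\ii=\sqrt{-1}$, $x_+=\max(x,0)$, and $1_E$ for the indicator of $E$. The {\it depth} of a complex number $\lambda$ is $-\im\lambda$.

\section{Bethe Ansatz Equations and $q$-Difference Equations}

We use the classical coordinate Bethe Ansatz in the following form \cite{Ya}, \cite{LW}, \cite{No}. Let $z_1,\dots,z_N$ be distinct nonzero numbers satisfying (\ref{BAE}), with no vanishing factor there and with $bz_j\neq a$. For $1\le x_1<\dots<x_N\le L$ put
\begin{equation}\label{psi}
\psi(x)=\sum_{\varpi\in S_N}{\rm sgn}(\varpi)\prod_{j<l}(1-2\Delta z_{\varpi j}+z_{\varpi j}z_{\varpi l})\prod_j(e^{-h}z_{\varpi j})^{x_j}.
\end{equation}
Then $T_{L,N}(h)\psi=\Lambda\psi$, the sum in the matrix product being over the upper row, where
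\begin{equation}\label{Lz}
\Lambda=e^{-hL/2}a^L\prod_j\frac{ab+(c^2-b^2)z_j}{a(a-bz_j)}+e^{hL/2}b^L\prod_j\frac{a^2-c^2-abz_j}{b(a-bz_j)} .
\end{equation}

The model has two evident symmetries. One complements all edges, and the other reflects the row and complements its horizontal edges. They give
\begin{equation}\label{sym}
\Lambda_{L,N}(h;a,b)=\Lambda_{L,L-N}(-h;a,b)=\Lambda_{L,N}(-h;b,a).
\end{equation}
The function $L^{-1}\log\Lambda_{L,N}$ is convex in $h$. It is Lipschitz in $(h,\log a,\log b,\log c)$, uniformly in $L$ and $N$.

Let $S(\zeta)$ be $\sin\zeta$, $\zeta$ or $\sinh\zeta$ according as $|\Delta|<1$, $|\Delta|=1$ or $|\Delta|>1$. Put $\epsilon=1$ if $\Delta>0$ and $\epsilon=-1$ if $\Delta\le0$. Choose $\eta$ of sign $\epsilon$ with $\Delta=\epsilon S'(\eta)$, taking $|\eta|\le\pi/2$ in the first case and $|\eta|=1$ in the second. Set
$$
\gamma=\begin{cases}|\eta|,&\Delta\le0,\\ \pi-\eta,&0<\Delta<1,\\ \infty,&\Delta\ge1,\end{cases}
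\qquad\qquad
h_0=\begin{cases}0,&\Delta\le1,\\ \eta,&\Delta>1.\end{cases}
$$
After multiplying the weights by a common constant we have
\begin{equation}\label{abc}
a=|S(\tau+\eta)|,\qquad b=|S(\tau)|,\qquad c=|S(\eta)|.
\end{equation}
Here $0<\tau<\gamma$, except that $\tau<-\eta$ when $\Delta\ge1$ and $a<b$. The substitution $z_j=\epsilon S(\zeta_j+\eta)/S(\zeta_j)$ gives
$$
1-2\Delta z_j+z_jz_l=\frac{S(\eta)S(\zeta_j-\zeta_l+\eta)}{S(\zeta_j)S(\zeta_l)} .
$$
It turns (\ref{Lz}) into Baxter's second order difference equation
\begin{equation}\label{TQ}
\epsilon^N\Lambda\,Q(\tau)=e^{-hL/2}a^LQ(\tau-\eta)+e^{hL/2}b^LQ(\tau+\eta),\qquad Q(\tau)=\prod_jS(\zeta_j-\tau).
\end{equation}
This is the periodic counterpart of the $q$-Sturm-Liouville equation of \cite{ILR}.

We write $\zeta=\delta+\ii\lambda$, where $\delta\in(0,\gamma)$ will be chosen so that the endpoints of the arc are real. Define
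\begin{equation}\label{ptheta}
p(\lambda)=\ii\log\frac{\epsilon S(\delta+\eta+\ii\lambda)}{S(\delta+\ii\lambda)},\qquad
\theta(\lambda)=-\ii\log\frac{S(\eta+\ii\lambda)}{S(\eta-\ii\lambda)},
\end{equation}
with logarithms real at $\lambda=0$. Then $z=e^{-\ii p(\lambda)}$, and (\ref{BAE}) follows from
\begin{equation}\label{logBAE}
p(\lambda_j)+\frac1L\sum_{l}\theta(\lambda_j-\lambda_l)=\frac{2\pi}L\Big(j-\frac{N+1}2\Big)+\ii h,\qquad1\le j\le N.
\end{equation}
Subsets of the $\lambda$-plane are understood modulo $\ii\pi$ if $S=\sin$, and modulo $\pi$ if $S=\sinh$.

\section{The Integral Equation}

Let $X=\RZ$ and $B_*=\infty$ if $|\Delta|\le1$. Let $X=\RZ/\pi\ZZ$ and $B_*=\pi/2$ if $|\Delta|>1$. Convolutions and Fourier transforms are taken on $X$. A {\it bell} is a nonnegative even function on $X$ which is nonincreasing on $(0,B_*)$. A convolution of bells is a bell. A bell $R$ satisfies $R(x-\mu)\ge R(x+\mu)$ for $x,\mu\in(0,B_*)$. Hence convolution with $R$ preserves the cone of odd functions which are $\le0$ on $(0,B_*)$.

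Put
$$
k_t(x)=\frac{S(2t)}{2\pi S(t+\ii x)S(t-\ii x)},\qquad\hbox{so that}\quad \pi k_t(x)=\partial_t\log|S(t+\ii x)|\quad(x\in\RZ).
$$
This kernel is odd in $t$. If $S=\sin$ and $0<t<\pi$, its Fourier transform is $\sinh((\frac\pi2-t)\omega)/\sinh\frac{\pi\omega}2$. In the other cases it is $e^{-t|\omega|}$ for $t>0$. Thus $k_t$ is the Poisson kernel of a strip of width $\pi/2$, a half-plane or a half-cylinder. For $s,t>0$, with $s,t\le\pi/2$ if $S=\sin$, it is a bell of mass at most $1$, and
\begin{equation}\label{semi}
k_{s+t}\le k_s*k_t .
\end{equation}
In the strip we only use this for $s,t<\pi/2$, where the difference is $k_{\pi/2-s}*k_{\pi/2-t}$. In the other cases there is equality. We abbreviate $k=k_\eta=\theta'/2\pi$.

For $0<B<B_*$ let $I=[-B,B]$ and $K\phi=k*(\phi1_I)$. The norm of $K$ on $C(I)$ is less than $1$. Write $\phi^\dr=(1-K)^{-1}\phi$ and define
\begin{equation}\label{rho}
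\rho=\frac{p'}{2\pi}+K\rho,\qquad Z(\lambda)=p(\lambda)+\int_I\theta(\lambda-\mu)\rho(\mu)\,d\mu,\qquad \xi=1^\dr(B).
\end{equation}
The first equation defines $\rho$ on all of $X$. We have $Z'=2\pi\rho$ and $Z(-x)=-\overline{Z(x)}$. So there are real numbers $n=n(B,\delta)$ and $h=h(B,\delta)$ with
\begin{equation}\label{nh}
Z(\pm B)=\pm\pi n+\ii h,\qquad n=\int_I\rho .
\end{equation}
On $X$ we use the notation
$$
m=\im p,\qquad f=\im Z,\qquad f_1=(f-h)1_I,\qquad f_0=f-f_1,\qquad g=1_I\re\rho,
$$
$$
\beta=\tfrac12k_\delta,\qquad\beta_1=(\beta-\beta(B))_+,\qquad\beta_0=\beta-\beta_1 .
$$
From the definitions and an integration by parts,
\begin{equation}\label{feq}
\re p'=\pi(k_\delta-k_{\delta+\eta}),\qquad m=\pi\int_\delta^{\delta+\eta}k_t\,dt,\qquad f=m+k*f_1 .
\end{equation}
For $\delta<\gamma/2$ we have $|S(\delta+\eta)|>S(\delta)$, so $m>0$ and $m'<0$ on $(0,B_*)$. If $\Delta<1$, the reflection $\delta\mapsto\gamma-\delta$ conjugates $p$ and $\rho$, and sends $(n,h)$ to $(n,-h)$.

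\begin{lem}\label{signs}
If $\delta\le\gamma/2$ then $\re\rho>0$ on $I$. If $\delta<\gamma/2$ then $\im\rho<0$ on $(0,B_*)$, so that $f_1$ is a bell and $f_0=\min(f,h)$. If moreover $\Delta>0$, then
\begin{equation}\label{attr}
g>\beta_1\ \hbox{ on } I,\qquad h_0<h<\min\big(m(0),\,\pi\eta/2B\big).
\end{equation}
\end{lem}

\begin{pf}
Let $\Delta>0$, so that $k$ is a bell. The Neumann series for $f'=m'+Kf'$ gives $f'\le m'<0$ on $(0,B_*)$. On $I$ we have $k*\beta_0<\beta(B)$. Hence, by (\ref{semi}),
$$
\beta_1-K\beta_1<\beta-k*\beta\le\re p'/2\pi\quad\hbox{on }I,
$$
and therefore $g>\beta_1$. The equation for $f$ at $x=0$ gives $h<m(0)$. It also shows that $f>0$, and on integration it gives $\int_Xf_0\le\int_Xm\le\pi\eta$, with equalities if $\Delta>1$. This proves the other bounds on $h$.

Let $\Delta\le0$ and put $y=\gamma/2-\delta$. Then $k=-k_\gamma$ and $p'(x)=2\pi k_{\gamma/2}(x+\ii y)$. Inverting $1+k_\gamma*$ on $X$ we obtain
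\begin{equation}\label{holes}
\rho(x)=\rho_\infty(x+\ii y)+R*(\rho1_{X\setminus I})(x),\qquad\widehat\rho_\infty=\frac1{2\cosh(\gamma\omega/2)},\qquad R=\rho_\infty*r .
\end{equation}
Here $\widehat r=\widehat k_\gamma/\widehat k_{\gamma/2}$, so $r$ is again a Poisson kernel, and a bell of mass at most $1$.

For $|t|<\gamma/2$ the transform of $2\re\rho_\infty(\cdot+\ii t)$ is $\cosh(t\omega)/\cosh(\gamma\omega/2)$. This is the Laplace transform, at $\omega^2/2$, of the exit time of Brownian motion from an interval. Hence $\re\rho_\infty(\cdot+\ii t)$ is a mixture of heat kernels of total mass $\frac12$. It is positive and has negative derivative on $(0,B_*)$. By the Cauchy--Riemann equations $\im\rho_\infty(x+\ii y)<0$ there, if $y>0$. Since $R$ is a bell of mass at most $\frac12$, iteration of (\ref{holes}) gives both signs.
\end{pf}

\begin{thm}\label{diffeo}
The map $(B,\delta)\mapsto(n,h)$ is a real analytic diffeomorphism of $(0,B_*)\times(0,\gamma)$ onto the domain
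$$
{\cal U}=(0,\tfrac12)\times\RZ\quad(\Delta<1),\qquad{\cal U}=(0,\tfrac12)\times(h_0,\infty)\quad(\Delta\ge1).
$$
We have $h>h_0$ if and only if $\delta<\gamma/2$. Moreover $\xi>0$, and
\begin{equation}\label{diff}
dn=2\xi\re\Omega,\qquad dh=\frac{2\pi}\xi\im\Omega,\qquad\hbox{where }\ \Omega=\rho(B)(dB-\ii\,d\delta).
\end{equation}
\end{thm}

\begin{pf}
The function $p$ depends only on $\delta+\ii\lambda$. So a variation of $(B,\delta)$ amounts to keeping $p$ fixed and moving the endpoints $B_\pm=\pm B$ of the contour by $dB_\pm=\pm dB-\ii\,d\delta$. From (\ref{rho}), $\partial\rho/\partial B_\pm=\pm\rho(B_\pm)\,k(\cdot-B_\pm)^\dr$. Since $K$ is symmetric, a fixed holomorphic function $G$ satisfies
\begin{equation}\label{var}
d\int_IG\rho=G^\dr(B)\,\Omega+G^\dr(-B)\,\overline\Omega .
\end{equation}
With $G=1$ this is the formula for $dn$.

Let $G_0(\mu)=\theta(B-\mu)+\theta(-B-\mu)$, which is real and odd, and put $\xi_1=1+G_0^\dr(B)/2\pi$. Differentiation of $2\ii h=Z(B_+)+Z(B_-)$ gives $dh=2\pi\xi_1\im\Omega$. Both $\xi$ and $\xi_1$ depend on $B$ only, and they tend to $1$ as $B\to0$. With $\chi=k(\cdot+B)^\dr(B)$ we have $d\Omega=-2\ii\chi\,\overline{\rho(B)}\,dB\wedge d\delta$. The forms $dn$ and $dh$ are closed, so Lemma \ref{signs} gives $\xi'=2\chi\xi$ and $\xi_1'=-2\chi\xi_1$. Hence $\xi>0$ and $\xi\xi_1=1$, an identity due to Korepin and Slavnov \cite{KS}. This proves (\ref{diff}). The Jacobian is $-4\pi|\rho(B)|^2\neq0$.

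Now let $\delta<\gamma/2$. By Lemma \ref{signs}, $n$ increases in $B$ and decreases in $\delta$, while $h$ decreases in both. Also
\begin{equation}\label{nformula}
n=\frac12\int_I1^\dr\,(k_\delta-k_{\delta+\eta}).
\end{equation}
As $\delta\to0$ this tends to $\frac12(1^\dr-K1^\dr)(0)=\frac12$, and as $B\to0$ it tends to $0$. So $0<n<\frac12$. Each level set of $n$ is the graph of an increasing function $\delta(B)$ on an interval $(0,B_1)$, and $h$ strictly decreases along it.

We examine the two ends of such a level set. As $B\to0$ we have $\delta\to0$, and (\ref{nformula}) gives $n=\pi^{-1}\arctan(B/\delta)+o(1)$. Therefore
\begin{equation}\label{smallB}
B/\delta\to\tan\pi n,\qquad h=\log(1/\delta)+O(1),\qquad f_1=O(1).
\end{equation}
As $B\to B_1$, either $B_1=B_*$ or $\delta\to\gamma/2$. For $\Delta\ge1$, (\ref{attr}) gives $h\to h_0$ in both cases.

For $\Delta<1$ we have $n(B,\gamma/2)\to\frac12$ as $B\to B_*$. If $\Delta\le0$ this follows from $\rho\ge\rho_\infty$. If $\Delta>0$ it follows by monotone convergence, since $\int_Xp'/2\pi=\eta/\pi$ and $\int_Xk=1-2\eta/\pi$. So the level set reaches the line $\delta=\gamma/2$, where $h=0$. The reflection $\delta\mapsto\gamma-\delta$ completes the proof.
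\end{pf}

\section{The Limiting Arc}

In this section $0<n<\frac12$ and $h>h_0$, and $(B,\delta)$ is given by Theorem \ref{diffeo}. For $\Delta<1$ we put $y=\gamma/2-\delta$. Define
\begin{equation}\label{Phi}
\Phi(\lambda)=\re\int_I\log S(\ii(\lambda-\mu))\,\rho(\mu)\,d\mu,\qquad
u(\lambda)=\im p(\lambda)-h+\Phi(\lambda+\ii\eta)-\Phi(\lambda-\ii\eta).
\end{equation}
Any branch of the logarithm which is continuous in $\mu$ may be used, because $\int_I\rho$ is real. Thus $\Phi$ is harmonic off $I$, and $u=\im Z-h$ for $|\im\lambda|<|\eta|$. Integration by parts gives, for real $t$ with $S(t)\ne0$,
\begin{equation}\label{Philine}
\Phi(x+\ii t)=\int_I\log|S(t+\ii(x-\mu))|\,g(\mu)\,d\mu+\tfrac12\,k_t*f_1(x).
\end{equation}
By this and the Plemelj formula, the continuation of $\Phi$ from above through $I$ is $\Phi+u$. If $X=\RZ$, then $u\to-h$ as $|\re\lambda|\to\infty$.

We work in the strip $\Sigma$ of points whose depth is between $0$ and $d_*$. Here $d_*=y$ for $\Delta\le0$, $d_*=\pi/2$ for $0<\Delta<1$, and $d_*=\infty$ for $\Delta\ge1$.

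\begin{lem}\label{rep}
Let $\Delta\le0$. Then $u<0$ on the line of depth $y$. If $\Delta<-1$, then $u<0$ also on the segment $\re\lambda=\pi/2$ of $\Sigma$.
\end{lem}

\begin{pf}
For $0\le d\le y$ the function $R_d=\re R(\cdot-\ii d)$ is a bell of mass at most $\frac12$. We claim that
$$
\im Z(x-\ii d)=2\pi\int_0^{y-d}\re\rho_\infty(x+\ii t)\,dt+R_d*f_0(x)-2\pi\int_0^dR_t*(1_{X\setminus I}\re\rho)(x)\,dt .
$$
For $d=0$ this follows from $f+k_\gamma*f=m+k_\gamma*f_0$. The $d$-derivatives of the two sides agree by (\ref{holes}), because $f_0'=2\pi1_{X\setminus I}\im\rho$. This proves the claim.

The last integral is nonnegative, since (\ref{holes}) gives $\re\rho>0$ on all of $X$. Taking $d=y$ we get $\im Z\le h/2$.

On the circle, $R_d*f_0$ is smallest at $x=\pi/2$. Also $R$ is the convolution of $R_d$ with the probability kernel whose transform is $1/\cosh(d\omega)$. Hence $R_d*f_0(\pi/2)\le R*f_0(\pi/2)$, and so $\im Z(\pi/2-\ii d)\le f(\pi/2)<h$.
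\end{pf}

\begin{lem}\label{key}
Let $\Delta>0$. Then $u<0$ at every point of $\Sigma$ of depth at least $\eta$. On the line of depth $\eta$ this refers to the boundary values from below.
\end{lem}

\begin{pf}
Put $m_d(x)=\im p(x-\ii d)$. For $d>\eta$, (\ref{Philine}) gives
\begin{equation}\label{deep}
u(x-\ii d)=m_d-h-\tfrac12(k_{d-\eta}-k_{d+\eta})*f_1-\pi\int_{d-\eta}^{d+\eta}k_t*g\,dt .
\end{equation}
If $\Delta<1$, then $m_d\le0$ for $y\le d\le\pi/2$, and $u(x-\ii\pi/2)=m_{\pi/2}-h-k_{\pi/2-\eta}*f_1<0$. If $\Delta=1$, then $u\to-h$ at infinity. If $\Delta>1$, then $u\to\eta-h-2\eta n<0$ as $d\to\infty$. The function $u$ is subharmonic in the region under consideration, so it remains to treat the line $d=\eta$.

Let $\ell=\pi\int_0^{2\eta}k_t\,dt=\log|S(2\eta+\ii x)/S(\ii x)|>0$. On that line
$$
-2u=2h-2m_\eta+f_1-k_{2\eta}*f_1+2\ell*g .
$$
We use $k_{2\eta}\le k*k$ and $f_1-k*f_1=m-f_0$ to obtain
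$$
-2u\ge(h+m-f_0)+(h-k*f_0)+(k*m-m_\eta)-m_\eta+2\ell*g .
$$
Write $\bar x=\min(|x|,B)$. The first bracket is at least $m(\bar x)$. Indeed it equals $m$ on $I$, and outside $I$ it equals $h-k*f_1$, which increases with $|x|$. The second bracket is nonnegative. So is the third: if $\delta+\eta\ge\gamma/2$ then $m_\eta\le0$, and otherwise we apply (\ref{semi}) to (\ref{feq}). It is therefore enough to prove
\begin{equation}\label{goal}
m(\bar x)-m_\eta(x)+2\,\ell*g(x)>0 .
\end{equation}
This is clear if $\delta+\eta\ge\gamma/2$, so assume $\delta+\eta<\gamma/2$.

For $\Delta\ge1$ put $\kappa_t=k_t$. For $\Delta<1$ put $W=\pi/2-\delta$, so that $W>3\eta/2$, and let $\kappa_t$ have transform $\sinh((W-t)\omega)/\sinh(W\omega)$ for $0<t<2W$. This is a rescaling of $k_t$. It is odd about $t=W$, and for $t\le W$ it is the Poisson kernel of a narrower strip, so $0\le\kappa_t\le k_t$. In all cases $k_{\delta+t}=\kappa_t*k_\delta$. Hence
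$$
m=2P*\beta,\qquad m_\eta=2P_1*\beta,\qquad\hbox{where }\ P=\pi\int_0^\eta\kappa_t\,dt,\quad P_1=\pi\int_\eta^{2\eta}\kappa_t\,dt .
$$
For $\Delta<1$, oddness allows us to replace the upper limit in $P_1$ by $\min(2\eta,2W-2\eta)$, and that in $\ell$ by $\min(2\eta,\pi-2\eta)$. It follows that $P$ and $P_1$ are bells and that $P_1\le\ell$.

Suppose first that $\Delta>1$ and $B\ge\pi/4$. Then $k_t(B)$ increases with $t$, so $m(B)\ge2\pi\eta\beta(B)$. Since $g>\beta-\beta(B)$ and $P_1$ has mass $\pi\eta$,
$$
2\ell*g>m_\eta-2\pi\eta\beta(B)\ge m_\eta-m(B),
$$
which gives (\ref{goal}).

In the remaining cases $\kappa_t*1_{[-b',b']}(x)$ is nonincreasing in $t$ whenever $|x|\le B\le b'\le B_*$. On the line this holds because $\int_0^s\kappa_t$ decreases in $t$ for each $s>0$. On the circle the $t$-derivative has the sign of
$$
-\sin2b'\,(\cos2x\cosh2t-\cos2b'),
$$
and $\cos2x\ge\max(0,\cos2b')$ because $B\le\pi/4$. Now $\beta_0$ is a positive superposition of such indicators. So $P*\beta_0\ge P_1*\beta_0$ on $I$, and
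$$
m(\bar x)\ge2P*\beta_0(\bar x)\ge2P_1*\beta_0(\bar x)\ge2P_1*\beta_0(x).
$$
On the other hand $2\ell*g>2P_1*\beta_1$ by (\ref{attr}). The sum of these two inequalities is (\ref{goal}).
\end{pf}

We now continue $\im Z-h$ into $\Sigma$. For $\Delta\le0$ put $w=u$. For $\Delta>0$ put $w=u$ at depths less than $\eta$, and define recursively
\begin{equation}\label{wdef}
w(\lambda)=w(\lambda+\ii\eta)+u(\lambda),\qquad
\rho(\lambda)=\rho(\lambda+\ii\eta)+\frac{p'(\lambda)}{2\pi}+\int_Ik(\lambda-\mu)\rho(\mu)\,d\mu
\end{equation}
at greater depths. By the Plemelj formula these are the continuations of $\im Z-h$ and $\rho$ through the open segments $(-B,B)-\ii j\eta$. They may jump across the {\it cuts} $\{x-\ii j\eta:|x|\ge B\}$, $j\ge1$. Lemma \ref{key} shows that
\begin{equation}\label{mono}
w(\lambda)<w(\lambda+\ii\eta),
\end{equation}
and that $w<0$ on both sides of every cut. We count the cuts as part of the set $\{w<0\}$. Let $D$ be the set of interior points of $\Sigma$ where $w>0$. Put $\varphi=w$ on $D$ and $\varphi=0$ elsewhere.

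\begin{thm}\label{arc}
The set $D$ is a Jordan domain, bounded by $I$ and by a regular analytic arc $\Gamma$ from $-B$ to $B$. The arc is symmetric about the imaginary axis, and its depth is less than $y$ if $\Delta<1$. No two of its points differ by a pole of $k$. The function $\rho$ is holomorphic near $\overline D$ and has no zero on $\Gamma$, and $d\nu=\rho(\lambda)\,d\lambda$ is a positive measure on $\Gamma$ of mass $n$. Furthermore
\begin{equation}\label{onarc}
Z(\lambda)=p(\lambda)+\int_\Gamma\theta(\lambda-\mu)\,d\nu(\mu),\qquad\lambda\in\Gamma,
\end{equation}
where $\theta$ is continued over $\Gamma\times\Gamma$ from the value $0$ on the diagonal, and
\begin{equation}\label{Phinu}
\Phi_\nu(\lambda):=\int_\Gamma\log|S(\ii(\lambda-\mu))|\,d\nu(\mu)=\Phi(\lambda)+\varphi(\lambda),\qquad\lambda\notin I.
\end{equation}
For fixed $n$ the arc depends continuously on $h$, and $\overline D$ shrinks to $0$ as $h\to\infty$.
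\end{thm}

\begin{pf}
Fix $n$ and let $h\to\infty$. By (\ref{smallB}) and (\ref{Philine}), $u$ stays bounded above on $\Sigma$ and tends to $-\infty$ uniformly outside any neighborhood of $0$. The same then holds for $w$, so $\{w\ge0\}$ shrinks to $0$.

If $0<\Delta<1$, assume for the moment that
\begin{equation}\label{P}
w<0\quad\hbox{at all depths in }[y,\pi/2].
\end{equation}
For $\Delta\ge1$, $w\to-\infty$ with the depth. Together with Lemma \ref{rep}, this shows in every case that $\{w\ge0\}$ is compact. It avoids the cuts, the singularities of $p$ and the bottom of $\Sigma$, and it meets the top exactly in $I$. By the maximum principle every component of $D$ adjoins $(-B,B)$, so $D$ is connected.

We show next that $\{w<0\}$ is connected. By the minimum principle each of its components is unbounded, or meets $X\setminus I$, a cut or the bottom. If $X=\RZ$, all these are joined through points with large $|\lambda|$ and along the bottom. If $\Delta<-1$, they are joined by the vertical segment of Lemma \ref{rep}.

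Let $\Delta>1$. Then $\int_X\re p'=0$ and $\int_Xk=1$, so the flux of $\nabla w$ through $X\setminus I$ is $2\pi\int_{X\setminus I}\re\rho=0$. Suppose the component containing $X\setminus I$ were bounded and met no cut. The outward flux through the rest of its boundary would be positive, which is impossible for a harmonic function. So a path in $\{w<0\}$ joins $X\setminus I$ to some cut. By (\ref{mono}) its downward translates join $X\setminus I$ and every cut to the region of large depth.

At a critical point on $\{w=0\}$, at least four sectors of alternating signs would meet. By the Jordan curve theorem this contradicts the connectedness of the two sets. A closed curve in $\{w=0\}$ is excluded for the same reason, since both sets adjoin the top. As $f'(\pm B)\ne0$, the zero set is a single regular arc $\Gamma$, transversal to the real axis at $\pm B$. On $\Gamma$ we have $\im Z=h$ and $Z'\neq0$, so $\re Z$ increases from $-\pi n$ to $\pi n$. This gives the assertions on $\nu$, and regularity gives the continuity in $h$. The assertion on the poles of $k$ follows from (\ref{mono}) and the bound on the depth.

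Let $\lambda\in\Gamma$, and deform $\Gamma$ to $I$ in $\int_\Gamma k(\lambda-\mu)\rho(\mu)\,d\mu$. A pole is crossed only if $\Delta>0$ and the depth of $\lambda$ exceeds $\eta$. By (\ref{mono}) it is the pole $\mu=\lambda+\ii\eta$, and it contributes $\rho(\lambda+\ii\eta)$. By (\ref{wdef}) the two sides of (\ref{onarc}) have the same derivative. They agree at $\lambda=B$, where no singularity is crossed. Formula (\ref{Phinu}) follows from Cauchy's theorem outside $\overline D$, and by continuation through $I$ inside $D$.

It remains to prove (\ref{P}). It holds for large $h$, and it is an open condition on $h$. When it holds, let $\lambda$ have depth in $[y,\pi/2]$. Then $\varphi(\lambda-\ii\eta)=0$, and (\ref{wdef}) and (\ref{Phinu}) give
$$
w(\lambda)\le u(\lambda)+\varphi(\lambda+\ii\eta)=\im p(\lambda)-h+\Phi_\nu(\lambda+\ii\eta)-\Phi_\nu(\lambda-\ii\eta)\le-h .
$$
For the last step, $\im p(\lambda)\le0$, and every $\mu\in\Gamma$ lies above $\lambda$ by at most $\pi/2$, so that
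$$
|S(\ii(\lambda-\mu)-\eta)|\le|S(\ii(\lambda-\mu)+\eta)|.
$$
This stronger bound passes to limits. So the condition is also closed, and it holds for all $h>0$.
\end{pf}

\section{Solutions of the Bethe Ansatz Equations of Large Size}

Parametrize $\Gamma$ by $\lambda^0(s)$, $0\le s\le1$, where $Z(\lambda^0(s))=2\pi n(s-\frac12)+\ii h$.

\begin{thm}\label{roots}
Let $0<n<\frac12$, $h>h_0$ and $N/L\to n$. For large $L$ the equations (\ref{logBAE}) have a solution, independent of $\tau$ and symmetric about the imaginary axis, for which the eigenvalue in (\ref{TQ}) is $\Lambda_{L,N}(h)$. It satisfies
$$
\max_j\Big|\lambda_j-\lambda^0\Big(\frac{j-1/2}N\Big)\Big|=O\Big(\Big|\frac NL-n\Big|+\frac1L\Big).
$$
In particular, the measure with mass $1/L$ at each root converges to $\nu$.
\end{thm}

\begin{pf}
We keep $n$ fixed and let the field vary.

{\it The linearized equation.} Let $K_\Gamma$ be the operator with kernel $k(\lambda-\mu)\,d\mu$ on $\Gamma$. By Theorem \ref{arc} the kernel is holomorphic near $\Gamma\times\Gamma$. Apply Cauchy's theorem to each term of the Fredholm series. It shows that, for $B'$ near $B$, the determinant for the arc belonging to $B'$ equals the determinant for $\Gamma$ prolonged by the segments from $\pm B$ to $\pm B'$. So $\det(1-K_\Gamma)$ is an analytic function of $B$ along the level set of $n$. For small $B$ the arc can be deformed to $I$. Hence $\det(1-K_\Gamma)=\det(1-K)\neq0$ along the whole level set.

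{\it Existence.} For bounded measurable functions $\lambda(s)$ uniformly close to $\lambda^0$, put
$$
{\cal F}(\lambda,\tilde n)(s)=p(\lambda(s))+\tilde n\int_0^1\theta(\lambda(s)-\lambda(s'))\,ds'-\ii h .
$$
This map is holomorphic for the supremum norm, and ${\cal F}(\lambda^0,n)=2\pi n(s-\frac12)$ by (\ref{onarc}). Its derivative in $\lambda$ at this point is $\phi\mapsto2\pi(1-K_\Gamma)(\rho\phi)$, which is invertible.

Divide $[0,1]$ into $N$ equal cells, and let $s_N$ be the midpoint of the cell containing $s$. By the implicit function theorem, for large $L$ the equation
$$
{\cal F}(\lambda,N/L)(s)=2\pi\frac NL\Big(s_N-\frac12\Big)
$$
has a unique solution in a fixed ball about $\lambda^0$. Its distance from $\lambda^0$ is $O(|N/L-n|+1/L)$.

For each $s$, the function $\mu\mapsto p(\mu)+\frac NL\int\theta(\mu-\lambda(s'))\,ds'$ is injective on a disc of fixed radius about $\lambda^0(s)$, because $\rho\ne0$ on $\Gamma$. Hence $\lambda(s)$ is constant on each cell. Since $\Gamma$ is simple, its values $\lambda_j$ on different cells are distinct. They solve (\ref{logBAE}), they are symmetric by uniqueness, and no factor of (\ref{BAE}) vanishes. All this is uniform for $h$ in a compact subinterval of $(h_0,\infty)$, on which the numbers $\zeta_j=\delta+\ii\lambda_j$ are analytic in $h$.

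{\it Identification.} Write $z_j=e^{h-\ii\alpha_j}$. For large $|z_j|$ the root $\zeta_j$ is a holomorphic function of $1/z_j$, vanishing at $0$. Hence for $h\ge h_1$, with $h_1$ independent of $L$, the system (\ref{logBAE}) is the fixed point equation of a contraction of the polydisc
$$
\Big|\alpha_j-\frac{2\pi}L\Big(j-\frac{N+1}2\Big)\Big|\le1,\qquad 1\le j\le N.
$$
The fixed point is analytic in $h$ and tends to the center as $h\to\infty$. Since $\Gamma$ shrinks to a point, we may choose $h_1$ so large that, for $h$ near $h_1$ and all large $L$, the solution constructed above lies in this polydisc. So for each large $L$ our solution continues analytically from the given field to $h=\infty$.

In this limit the vector (\ref{psi}), divided by $\prod_{j<l}z_jz_l$, tends to a nonzero multiple of the positive vector $\prod_{j<l}\sin(\pi(x_l-x_j)/L)$. For large $h$ it is therefore not orthogonal to the left Perron--Frobenius vector, and so its eigenvalue is $\Lambda_{L,N}(h)$. The matrix $T_{L,N}(h)$ is irreducible, so $\Lambda_{L,N}$ is analytic in $h$. The identity (\ref{TQ}) with $\Lambda=\Lambda_{L,N}(h)$ thus persists down to the given field.
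\end{pf}

\section{The Free Energy}

\begin{thm}\label{free}
Let the weights be given by (\ref{abc}). The limit (\ref{Fdef}) exists for all $n\in[0,1]$ and $h\in\RZ$. It is determined by the symmetries (\ref{sym}) and the following statements.

{\rm(i)} Let $(n,h)\in{\cal U}$ correspond to $(B,\delta)$, and put $v=\delta-\tau$. If $0<\tau<\delta$, then
\begin{equation}\label{FA}
F(n,h)=\log a-\frac h2+\int_{-B}^B\log\frac{\epsilon S(v+\eta+\ii\mu)}{S(v+\ii\mu)}\,\rho(\mu)\,d\mu .
\end{equation}
If $\tau>\delta$, or if $\Delta\ge1$ and $\tau<-\eta$, then
\begin{equation}\label{FB}
F(n,h)=\log b+\frac h2+\int_{-B}^B\log\frac{\epsilon S(v-\eta+\ii\mu)}{S(v+\ii\mu)}\,\rho(\mu)\,d\mu .
\end{equation}
The logarithms are real at $\mu=0$. The two expressions continue each other analytically through $\tau=\delta$, and $F$ is real analytic on $\cal U$.

{\rm(ii)} If $\Delta\ge1$, $a>b$ and $|h|\le h_0$, then $F(n,h)=\log a+h(n-\frac12)$.

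{\rm(iii)} $F(\frac12,h)=\lim_{n\uparrow1/2}F(n,h)$, and $F(0,h)=\max(\log a-\frac h2,\log b+\frac h2)$.
\end{thm}

\begin{pf}
(i) Put $\lambda=\ii v$. The right sides of (\ref{FA}) and (\ref{FB}) are real, and they equal
$$
{\cal A}=\log a-\frac h2+\Phi(\lambda+\ii\eta)-\Phi(\lambda),\qquad
{\cal B}=\log b+\frac h2+\Phi(\lambda-\ii\eta)-\Phi(\lambda).
$$
Since $\im p(\lambda)=\log(a/b)$, we have ${\cal A}-{\cal B}=u(\lambda)$. The continuation of $\Phi$ from above is $\Phi+u$, so $\cal B$ is the continuation of $\cal A$ through $v=0$. A small deformation of the contour shows that this continuation is jointly analytic in $(B,\delta,\tau)$.

For $\Delta<1$ the reflection $(\delta,\tau)\mapsto(\gamma-\delta,\gamma-\tau)$ exchanges the two formulas, in agreement with (\ref{sym}). By this and the uniform Lipschitz bound we may assume that $h>h_0$, and we may exclude a discrete set of values of $\tau$.

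By Theorem \ref{roots} and (\ref{Phinu}), the moduli of the two terms of (\ref{Lz}) grow with the exponential rates
$$
{\cal A}_\nu={\cal A}+\varphi(\lambda+\ii\eta)-\varphi(\lambda),\qquad
{\cal B}_\nu={\cal B}+\varphi(\lambda-\ii\eta)-\varphi(\lambda).
$$
When these differ, $F$ exists and is the larger one. The arc $\Gamma$ meets the imaginary axis at a single point $\ii v_0$.

Let $\Delta\le0$. Then $\delta-\gamma<v<\delta$, so $\varphi(\lambda\pm\ii\eta)=0$. Thus ${\cal A}_\nu-{\cal B}_\nu=u(\ii v)$, which is analytic and nonconstant in $v$. To find its sign, take a sequence with $N$ odd. Symmetric pairs of roots contribute positive factors to (\ref{TQ}). The middle root makes the two terms of (\ref{Lz}) have opposite signs, the first being positive if $v>v_0$ and the second if $v<v_0$. Since $\Lambda_{L,N}>0$, the positive term has the larger modulus. So, for every sequence, $F={\cal A}_\nu$ if $v>v_0$ and $F={\cal B}_\nu$ if $v<v_0$. This gives $\cal A$ for $v>0$. It gives ${\cal A}-u={\cal B}$ for $v_0<v<0$, and $\cal B$ for $v<v_0$.

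Let $\Delta>0$. Now we use
\begin{equation}\label{AB}
{\cal A}_\nu-{\cal B}_\nu=\log\frac ab-h+\int_\Gamma\log\left|\frac{S(v+\eta+\ii\mu)}{S(v-\eta+\ii\mu)}\right|d\nu(\mu).
\end{equation}
If $0<v<\delta$, the integrand is nonnegative and $\log(a/b)>m(0)>h$. Hence $F={\cal A}_\nu={\cal A}$.

Next let $-d_*<v<0$. If $\lambda\in D$, then (\ref{wdef}) and (\ref{mono}) give ${\cal A}_\nu={\cal B}>{\cal B}_\nu$. If $\lambda\notin\overline D$, they give ${\cal B}_\nu={\cal B}$ and ${\cal A}_\nu={\cal B}+u(\lambda)+\varphi(\lambda+\ii\eta)<{\cal B}$. In both cases $F={\cal B}$.

There remain the case $\Delta\ge1$, $\tau<-\eta$, and the case $\Delta<1$, $v<-\pi/2$. In the latter we replace $v$ by $v+\pi$, which is less than $\pi/2$. In both cases we then have $v>\delta+\eta$ and ${\cal B}_\nu={\cal B}$. The integrand of (\ref{AB}) is at most $\log[S(v+\eta)/S(v-\eta)]$. By the concavity of $\log S$ this is at most
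$$
2\log\frac{S(v-\delta)}{S(v-\delta-\eta)}=2\log\frac ba .
$$
As $n<\frac12$, the difference (\ref{AB}) is negative, and $F={\cal B}$.

(ii) For $h=\pm h_0$ the model is stochastic \cite{GS}. In detail, $b_1=be^{-h}/a$ and $b_2=be^h/a$ lie in $(0,1)$, and $(1-b_1)(1-b_2)=c^2/a^2$. The two kinds of corner occur equally often in a row. Hence each row sum of $a^{-L}e^{h(L/2-N)}T_{L,N}$ is the trace of a product of stochastic $2\times2$ matrices, and equals $1+b_1^Nb_2^{L-N}$. This proves (ii) at $h=\pm h_0$, and convexity gives the upper bound in between. For the lower bound, shift a block of $N$ occupied edges by one step in each row. Such a row has weight $c^2a^{L-2}e^{h(N-L/2)}$.

(iii) We can insert a column whose vertical edges are all empty or all occupied. This shows that $\Lambda_{L+1,N}$ and $\Lambda_{L+1,N+1}$ are at least $C^{-1}\Lambda_{L,N}$, with $C$ independent of $L$ and $N$. If $N/L\to\frac12$, compare $(L,N)$ with $(L+j,N)$ and with $(L-j,N-j)$, where $j/L$ is small and fixed. This gives the first assertion.

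If $N/L\to0$, comparison with $(L-N,0)$ gives the lower bound. A row has at most $2N$ vertices with an occupied vertical edge. So every row sum is at most $2\binom LNC^N\max(ae^{-h/2},be^{h/2})^L$, which gives the upper bound.
\end{pf}

\section{The Surface Tension}

The surface tension at vertical density $n$ and horizontal density $n'$ is
$$
\sigma(n,n')=\sup_h\big[h(n'-\tfrac12)-F(n,h)\big],\qquad(n,n')\in(0,1)^2 .
$$
By (\ref{sym}), $\sigma(n,n')=\sigma(1-n,1-n')$. Also $\sigma(n,n')=\sigma(n',n)$. To see this, let $\sigma_L$ be the same transform of $L^{-1}\log\Lambda_{L,N}$. Let $\cal Z$ be the zero field partition function of the $L\times L'$ torus with $N$ occupied vertical edges per row and $N'$ occupied horizontal edges per column. The column transfer matrix gives
$$
{\cal Z}\le2^{L'}\exp\big(-LL'\sigma_{L'}(N'/L',N/L)\big).
$$
By the G\"artner--Ellis theorem we can choose $N'$ with $N'/L'\to n'$ as $L'\to\infty$, so that ${\cal Z}\ge\exp(-LL'\sigma_L(N/L,n')-o(L'))$. Hence $\sigma_L(N/L,n')\ge\sigma(n',N/L)-L^{-1}\log2$. Letting $L\to\infty$ and exchanging the roles of $n$ and $n'$ proves the symmetry.

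For $\Delta\ge1$ we may assume $a>b$. Let $E$ be the point $(\frac12,\frac12)$ if $\Delta<1$, the diagonal $n'=n$ if $\Delta=1$, and the lens
$$
\left|\log\frac{n'(1-n)}{n(1-n')}\right|\le2\tau
$$
if $\Delta>1$.

\begin{thm}\label{tension}
On $\cal U$ we have
\begin{equation}\label{PDE}
\xi^4F_{nn}+\pi^2F_{hh}=0,\qquad F_{hh}>0 .
\end{equation}
The surface tension is real analytic on $(0,1)^2\setminus E$, with positive definite Hessian. At the point $(n,\frac12+F_h(n,h))$, where $(n,h)\in{\cal U}$, the determinant of the Hessian is $\pi^2/\xi^4$. If $\Delta\ge1$, then $\sigma=h_0|n-n'|-\log a$ on $E$.
\end{thm}

\begin{pf}
Integration by parts in (\ref{rho}) gives $(1-K)Z=p-\frac n2G_0-\ii hK1$, with $G_0$ as in the proof of Theorem \ref{diffeo}. Since $\xi\xi_1=1$, it follows that
\begin{equation}\label{pdr}
p^\dr(\pm B)=\pm\pi n/\xi+\ii\xi h .
\end{equation}
Write the logarithm in (\ref{FA}) or (\ref{FB}) as $-\ii\tilde p(\mu)$. Like $p$, the function $\tilde p$ depends only on $\delta+\ii\mu$ and satisfies $\tilde p(-x)=-\overline{\tilde p(x)}$. Define $\tilde\rho,\tilde n,\tilde h$ from $\tilde p$ by (\ref{rho}) and (\ref{nh}). Then (\ref{diff}) and (\ref{pdr}) hold for these quantities, with the same $\xi$. By (\ref{var}) the integral in (\ref{FA}) or (\ref{FB}) has differential $\tilde h\,dn+\tilde n\,dh$. Thus $F_n=\tilde h$ and $F_h=\tilde n\mp\frac12$. With $J=\im(\tilde\rho(B)/\rho(B))$, formula (\ref{diff}) gives
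$$
F_{nn}=\pi J/\xi^2,\qquad F_{hh}=-\xi^2J/\pi .
$$
This proves the equation in (\ref{PDE}) for $\delta\ne\tau$, and by continuity everywhere.

By convexity $Y=F_{hh}\ge0$. It satisfies the elliptic equation $Y_{nn}+(\pi^2\xi^{-4}Y)_{hh}=0$. By the strong maximum principle, $Y>0$ or $Y\equiv0$. Now $F_h\to\frac12$ as $h\to\infty$, so $Y\equiv0$ would force $F_h\equiv\frac12$. But comparison of $\tilde p$ with $p$ shows that $n'=\frac12+F_h$ is
\begin{equation}\label{nprime}
n(B,\delta-\tau),\qquad1-n(B,\tau-\delta),\qquad1-n(B,\delta-\tau-\eta)
\end{equation}
in the three cases of Theorem \ref{free}(i), respectively. So $n'<1$, and hence $F_{hh}>0$.

Consequently $\sigma$ is analytic at $(n,n')$, with $\sigma_{n'n'}=1/F_{hh}>0$ and Hessian determinant $-F_{nn}/F_{hh}=\pi^2/\xi^4$. If $\Delta<1$, then $n'$ runs through $(0,1)$ as $h$ runs through $\RZ$. The symmetries of $\sigma$ then reach every point but the center.

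Let $\Delta\ge1$ and $n<\frac12$. By (\ref{sym}) the fields $h<-h_0$ correspond to $-h$ and $-\tau-\eta$, so for them $n'=n(B,\delta+\tau)$. We must find the limits of $n'$ as $h\downarrow h_0$ and as $h\uparrow-h_0$.

If $\Delta>1$, the nonnegative function $\beta-\beta(\pi/2)$ is a supersolution of the equation for $g$. So $\beta_1\le g\le\beta-\beta(\pi/2)$, and $n(B,\delta)$ increases to $\frac12(1-\tanh\delta)$ as $B\to\pi/2$. In our limits, therefore, $B\to\pi/2$ and $\tanh\delta\to1-2n$. By (\ref{nprime}), $n'/(1-n')\to e^{\pm2\tau}n/(1-n)$.

If $\Delta=1$, the bound $n\ge\int\beta_1$ forces $\delta\to\infty$. By (\ref{nformula}),
$$
1-2n(B,\delta)=\int_{X\setminus I}k_\delta\,(1+K1^\dr).
$$
Since $k_{\delta\pm\tau}/k_\delta\to1$ uniformly, $n'\to n$.

In both cases the fields with $|h|>h_0$ produce exactly the points outside $E$. On $E$ the supremum defining $\sigma$ is attained in $[-h_0,h_0]$, and Theorem \ref{free}(ii) gives its value.
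\end{pf}

\section{Conclusions and Perspectives}

We have found the limiting distribution of the zeros of the polynomial solution of (\ref{TQ}) which belongs to the largest eigenvalue. It yields the free energy of the six-vertex model for all positive weights and all fields. By Theorem \ref{tension}, the Euler--Lagrange equation associated with the surface tension is elliptic, with analytic coefficients, at every interior slope outside $E$.

Two related questions are not settled here. At $n=\frac12$ we obtained the free energy by continuity, without describing the roots near the ends of the arc. We have also treated only the periodic chain. The open chain equations of \cite{ILR} with general complex parameters have several sources and a reflected kernel, and one would need an analogue of Lemma \ref{key} for systems of arcs.

\end{document}
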